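\documentclass[12pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,stmaryrd}
\usepackage{hyperref}
\usepackage[margin=2cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\h}{\mathrm{h}}
\newcommand{\vv}{\mathrm{v}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\cc}{\mathbf{c}}
\newcommand{\mm}{\mathbf{m}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\Dt}{\mathcal{D}_t}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}
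\newcommand{\uX}{\underline{X}}
\newcommand{\uP}{\underline{P}}
\newcommand{\uu}{\underline{u}}
\newcommand{\ur}{\underline{\rho}}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\dv}{div}

\title{Approximating a continuously stratified Euler flow\\ by exact multi-layer flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the passage from many layers to a continuous stratification in the full incompressible Euler equations, in dimension two or three, with a free surface or a rigid lid. We make no hydrostatic approximation and add no diffusivity, viscosity or surface tension. The $N$-layer problem is then ill-posed in Sobolev spaces, because of the Kelvin--Helmholtz instability.

We prove that every stratified flow with sufficiently many derivatives is nevertheless a limit of exact $N$-layer flows, on any compact time interval on which it is regular and its free surface, if any, satisfies the Taylor sign condition. Interfaces and mid-layer velocities converge at the rate $1/N^2$. The flow may have any amplitude and may overturn. In dimension two the layers can always be taken irrotational.

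The proof rests on a time-dependent counterpart of a theorem of Chen and Walsh: a regular flow persists, up to an error $\mathcal O(\eps)$, under any measurable perturbation of size $\eps$ of its density profile. The perturbed data must be analytic along the layers, but only with a radius of order $\eps=1/N$. We show that this order is optimal.
\end{abstract}

\section{Introduction}

\paragraph{Equations at stake}
We consider the Euler equations with variable density and gravity $g\geq0$,
\begin{equation}\label{euler}
\partial_t\varrho+\mathbf u\cdot\nabla\varrho=0,\qquad
\varrho\,(\partial_t\mathbf u+\mathbf u\cdot\nabla\mathbf u+g\ee)+\nabla \mathrm p=0,\qquad \dv\mathbf u=0,
\end{equation}
in dimension $d+1$, where $d\in\{1,2\}$ and $\ee$ is the upward unit vector. The flow is horizontally periodic and lies above a flat bottom. On top it has either a free surface, case (FS), or a rigid lid, case (RL).

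We call the flow \emph{stratified} if the fluid is foliated by material surfaces of constant density. These \emph{leaves} are labelled from bottom to top by $r\in[0,1]$, and $\rho(r)$ is the density profile. We parametrize the leaf $r$ by $x\in\T^d\mapsto\Phi(t,x,r)$; it need not be a graph. As the leaves are material, the velocity at the point $\Phi$ has the form
\[u=\Dt\Phi,\qquad \Dt:=\partial_t+V\cdot\nabla_x,\]
for some $V(t,x,r)\in\R^d$. On the fixed domain $\Omega=\T^d\times(0,1)$, equations \eqref{euler} become
\begin{equation}\label{SL}
\left\{\begin{array}{l}
\partial_tJ+\nabla_x\cdot(JV)=0,\qquad J:=\det D\Phi,\\[2pt]
\rho\,(D\Phi)^t\big(\Dt^2\Phi+g\ee\big)+\nabla p=0,\\[2pt]
\Phi\cdot\ee|_{r=0}=0,\qquad p|_{r=1}=0\ \text{ (FS)}\quad\text{or}\quad \Phi\cdot\ee|_{r=1}=1\ \text{ (RL)},
\end{array}\right.
\end{equation}
where $D$ and $\nabla$ act on $(x,r)$.

Neither $\rho$ nor $V$ is differentiated with respect to $r$, so \eqref{SL} covers both usual descriptions of a stratified fluid. In a \emph{continuously stratified flow} all the unknowns are regular. In an \emph{$N$-layer flow}, $\rho$ is constant on each interval $I_i=(\frac{i-1}N,\frac iN)$, the functions $\Phi$ and $p$ are Lipschitz on $\Omega$, and $V$ and $u$ are Lipschitz on each layer $\T^d\times I_i$. The continuity of $\Phi$ and $p$ encodes the kinematic and dynamic conditions at the interfaces, which are vortex sheets.

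\paragraph{Stability aspects}
The continuously stratified problem is locally well-posed in Sobolev spaces, under the Taylor sign condition in case (FS); see for instance \cite{DLS,Fradin1,Fradin2}. The layered problem is not. At an interface with densities $\rho_\pm$ and velocity jump $\llbracket u\rrbracket$, a mode of large wavenumber $k$ along the jump grows at a rate equivalent to
\begin{equation}\label{KH}
\frac{\sqrt{\rho_+\rho_-}}{\rho_++\rho_-}\,\big|\llbracket u\rrbracket\big|\,|k|,
\end{equation}
even if the heavier fluid is below. This Kelvin--Helmholtz instability causes ill-posedness \cite{Ebin,KL}. Solutions are known to exist locally for analytic data \cite{SSBF,SS}, or with surface tension \cite{Lannes}. These results concern one interface and do not provide a time of existence when $N$ interfaces lie at distance $1/N$ from each other.

When the layers discretize a regular flow, however, the jumps have size $1/N$. By \eqref{KH} one may then hope that the radius of analyticity decreases only at speed $\mathcal O(1/N)$. A radius comparable to the thickness of a layer would suffice, and such a requirement leaves no analyticity constraint on the limit. We prove that this is the case.

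\paragraph{Main results}
Fix a continuously stratified flow of class $C^{14}$ on a time interval $[0,T]$, with the Taylor sign condition in case (FS). We do not assume that the flow or $T$ is small, that the stratification is stable, or that the leaves are graphs.

Our first result (Theorem \ref{thm:wp}) is that this flow persists when its density profile is replaced by \emph{any} measurable profile at distance $\mathcal O(\eps)$ in $L^\infty$. The initial leaves and velocity may also be perturbed by $\mathcal O(\eps)$, in a norm which requires analyticity in $x$ with radius $\lambda\eps$ and no regularity of the velocity in $r$. The perturbed solution exists on all of $[0,T]$ and stays at distance $\mathcal O(\eps)$.

Our second and principal result (Theorem \ref{thm:conv}) is that explicit layered data launch exact $N$-layer solutions of \eqref{euler} on $[0,T]$ which converge to the given flow. The error is $\mathcal O(1/N^2)$ on the interfaces and on the mid-layer velocities. The layers can be taken irrotational if and only if the vorticity of the given flow is tangent to its leaves, which is always true in dimension two.

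Our third result (Theorem \ref{thm:sharp}) is that the order of the radius cannot be improved. Near a shear flow $U$, data which are arbitrarily close to the layered shear, in the analytic norm of radius $\lambda/N$ with $\lambda<\frac T2\max|U'|$, can develop a singularity at time $T$.

The first two results rely on three ingredients:
\begin{enumerate}
\item a description of the perturbed flow by one divergence-free \emph{displacement}, written in the Lagrangian coordinates of the regular flow, for which the constraint and the boundary conditions are exactly linear;
\item a \emph{stability} estimate in which the linearized equations lose no derivative, so that analyticity is spent only on terms carrying a factor $\mathcal O(\eps)$;
\item a \emph{consistency} argument in which a sawtooth corrector absorbs the whole error of order $1/N$.
\end{enumerate}
Our constants depend on the aspect ratio of the flow, and we make no claim on the hydrostatic limit.

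\paragraph{Related works}
Chen and Walsh \cite{CW} proved that a class of small-amplitude, two-dimensional, periodic \emph{traveling} waves depends in a Lipschitz way on the density profile in $L^\infty$. This justifies many-layer approximations of those waves. For the initial-value problem, Adim \cite{Adim} proved convergence at the rate $1/N^2$ in the two-dimensional \emph{hydrostatic} equations with a fixed Gent--McWilliams \emph{diffusivity}, building on Bianchini and Duch\^ene \cite{BD}. Stability with respect to the density profile in that model is studied in \cite{ABD}. The non-hydrostatic problem is raised in \cite{Adim}, where the Kelvin--Helmholtz instability is identified as the obstacle. We solve it without regularizing the equations, and we know of no earlier convergence result for time-dependent multi-layer Euler flows as $N\to\infty$.

The opposite limit, in which a thin transition layer collapses onto one interface, is studied in \cite{James,BP,CLS,EFM1,EFM2,Fradin3}. Closest in spirit are the works of Enciso, Fern\'andez and Meyer \cite{EFM1,EFM2}. They desingularize an analytic vortex sheet in a homogeneous fluid, for a short time, by a continuum of parallel sheets, and they observe that analyticity is needed only along the sheets.

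Several of our tools are classical. Shrinking radii of analyticity come from the abstract Cauchy--Kowalevski theory \cite{Nishida,SSBF}. The $L^2$ part of our linear estimate follows Lindblad \cite{Lindblad}, and our change of pressure is Alinhac's good unknown \cite{Alinhac}. The way we obtain bounds in $L^\infty_r$ is borrowed from the theory of laminates \cite{CKV}. Sampling at the middle of the layers is the choice made in \cite{Adim}. The singular solutions are built by the method of Duchon and Robert \cite{DR} and Caflisch and Orellana \cite{CO}.

\paragraph{Outline of the paper}
Section \ref{S2} fixes the notations and Section \ref{S3} gathers the tools. Section \ref{S4} contains the reduction to a displacement, the linear estimates and the proof of Theorem \ref{thm:wp}. Theorem \ref{thm:conv} is proved in Section \ref{S5}, and Theorem \ref{thm:sharp} in Section \ref{S6}.

\section{Notations and conventions}\label{S2}

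We fix $T>0$ and an integer $s\geq4$. We set $\T=\R/2\pi\mathbb Z$ and $y=(x,r)$. A dot denotes $\partial_t$. Vectors of $\R^{d+1}$ are split as $w=(w_\h,w_\vv)\in\R^d\times\R$, and matrices into blocks $A_{\h\h},A_{\h\vv},\dots$. The adjugate matrix $\adj A$ satisfies $(\adj A)A=(\det A)\,{\rm Id}$. All parametrizations $\Phi$ are such that $\Phi-(x,0)$ is periodic in $x$. The \emph{rigid boundaries} are $r=0$ and, in case (RL), $r=1$.

A regular stratified flow can be parametrized by following the particles, so that $V=0$.

\begin{definition}
A \emph{reference flow} is a solution $(\rho,\Phi,V,p)=(\ur,\uX,0,\uP)$ of \eqref{SL} such that:
\begin{itemize}
\item $\ur>0$, and $\ur,\uX,\uP$ are of class $C^{s+10}$ on $[0,T]\times\overline\Omega$;
\item each $\uX(t)$ is an orientation-preserving embedding of $\overline\Omega$ into $\T^d\times[0,\infty)$;
\item in case (FS), the Taylor sign condition $\partial_r\uP<0$ holds on $r=1$.
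\end{itemize}
Its velocity is $\uu=\partial_t\uX$.
\end{definition}

A reference flow is fixed from now on, and $\eps>0$ is small. We denote by $X$ and $P$ the functions obtained by discarding the Fourier modes $|k|>\eps^{-1/2}$, in the variable $x$, of $\uX-(x,0)$ and $\uP$. They satisfy the boundary conditions in \eqref{SL}. We set
\[\nu=\partial_rX,\qquad J_X=\det DX .\]

We use the following functional spaces.
\begin{itemize}
\item $\cH$ is the space of divergence-free $w\in L^2(\Omega)^{d+1}$ with $w_\vv=0$ on the rigid boundaries. Its orthogonal complement $\cH^\perp$ consists of the $\nabla q$ with $q\in H^1(\Omega)$ and, in case (FS), $q|_{r=1}=0$.

\item For $k\geq4$, $E^k$ is the space with norm $\|f\|_k=\|f\|_{L^2_rH^k_x}+\|f\|_{L^\infty_rH^{k-2}_x}$. It embeds in $L^\infty(\Omega)$ and is stable under multiplication by bounded functions of $r$. The norm $\|f\|_{k+1}$ is equivalent to $\|f\|_k+\|\nabla_xf\|_k$.

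\item For $\sigma\geq0$ and $\ell\in\N\cup\{\infty\}$ we set
\[\|f\|_{k,\sigma}^{(\ell)}=\sum_{\alpha\in\N^d,\ |\alpha|\leq\ell}\frac{\sigma^{|\alpha|}}{\alpha!}\|\partial_x^\alpha f\|_k,\qquad \|f\|_{k,\sigma}=\|f\|_{k,\sigma}^{(\infty)}.\]

\item Given two parameters $L>0$ and $\delta\geq\eps$, chosen in Section \ref{S4}, we define the radius $\sigma(t)$ by
\begin{equation}\label{sigma}
\dot\sigma=-(L\sigma+\delta),\qquad\sigma(T)=\delta .
\end{equation}
\emph{We always assume that $\sigma(0)\leq\sqrt\eps$}, so that $\delta\leq\sqrt\eps$. For $f\in C([0,T];E^s)$ we set
\begin{align*}
\|f\|_{\cB}&=\sup_{t}\|f\|_{s,\sigma(t)}+\delta\int_0^T\|f\|_{s+1,\sigma(t)}\,dt,\\
[f]&=\sup_{t}\|f\|_{s,\sigma(t)}+\int_0^T\|f\|_{s+1,\sigma(t)}\,dt\ \leq\ \delta^{-1}\|f\|_\cB,
\end{align*}
and for $f\in C^2([0,T];E^s)$ we set
\[\|f\|_\cX=\big\|\big(f,\dot f,\nabla_xf,\ddot f,\nabla_x\dot f,\delta\nabla_x^2f\big)\big\|_\cB,\qquad \|f\|_\cY=\|f\|_\cX+\|\partial_rf\|_\cB .\]
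The corresponding Banach spaces are $\cB$, $\cX$ and $\cY$. By interpolation, their elements are continuous in time with values in every $E^k$.
\end{itemize}

We write $a\lesssim b$ for $a\leq Cb$, and $f=\mathcal O_\cB(b)$ for $\|f\|_\cB\lesssim b$, and likewise for other spaces. Up to the end of Section \ref{S5}, constants depend only on the reference flow, on $T$, $g$, the indices of regularity, and the number $M$ in \eqref{data}. In particular \emph{they do not depend on $\eps$, $\delta$, $L$ or $\ell$}.

A \emph{coefficient} is a function $c(t,y)$ such that $\sup_t\|\partial_{t,y}^\beta c\|_{s+4,\sqrt\eps}\lesssim1$ for $|\beta|\leq2$, these derivatives being continuous in time with values in $E^s$. Coefficients are $\mathcal O_\cY(1)$, and their $x$-derivatives up to order $s+2$ are uniformly bounded.

A solution of \eqref{SL} is \emph{tangentially analytic} if $\Phi=X+\theta\nu$ for a scalar function $\theta$, and if $\theta$, $\partial_r\theta$, $\dot\theta$, $\ddot\theta$, $V$, $\dot V$ are continuous in time for a norm $\|\cdot\|_{s,\sigma_1}$ with $\sigma_1>0$. The form of $\Phi$ only fixes the parametrization of nearby leaves. If $\Phi(t)$ is bi-Lipschitz, such a solution gives a weak solution $(\rho,u,p)\circ\Phi^{-1}$ of \eqref{euler}. Indeed, if $\varphi$ is a smooth function of the Eulerian variables, then $\Dt(\varphi\circ\Phi)=(\partial_t\varphi+\mathbf u\cdot\nabla\varphi)\circ\Phi$. The first equation of \eqref{SL} yields
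\[\frac d{dt}\int_\Omega J f\,\varphi\circ\Phi=\int_\Omega J\,\Dt(f\,\varphi\circ\Phi),\]
and it suffices to take $f=1$, $f=\rho$ and $f=\rho u$.

\section{Technical tools}\label{S3}

We shall use that, for any numbers $e_\alpha$ and with $1_j$ the unit multi-indices,
\begin{equation}\label{dsigma}
\partial_\sigma\sum_{|\alpha|\leq\ell}\frac{\sigma^{|\alpha|}}{\alpha!}e_\alpha=\sum_{j=1}^d\ \sum_{|\alpha|\leq\ell-1}\frac{\sigma^{|\alpha|}}{\alpha!}e_{\alpha+1_j}.
\end{equation}

\begin{lemma}\label{lem:prod}
Let $k\geq4$ and $0\leq\sigma\leq\sqrt\eps$.
\begin{enumerate}
\item $\|f_1f_2\|_{k,\sigma}^{(\ell)}\lesssim\|f_1\|_{k,\sigma}^{(\ell)}\|f_2\|_{4,\sigma}^{(\ell)}+\|f_1\|_{4,\sigma}^{(\ell)}\|f_2\|_{k,\sigma}^{(\ell)}$.
\item $\sum_{|\alpha|\leq\ell}\frac{\sigma^{|\alpha|}}{\alpha!}\|[\partial_x^\alpha,c]f\|_k\lesssim\sigma\|c\|_{k+1,\sigma}\|f\|_{k,\sigma}^{(\ell-1)}$.
\item If $f$ is a trigonometric polynomial in $x$ of degree at most $3\eps^{-1/2}$, then $\|f\|_{k,\sigma}\lesssim\|f\|_k$.
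\item If $\|1/f\|_k+\|f\|_{k+1,\sigma}\lesssim1$ and $\eps$ is small, then $\|1/f\|_{k,\sigma}\lesssim1$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $\sigma=0$, the first item is the tame product estimate in $H^k_x$ and $H^{k-2}_x$, applied for almost every $r$. By the Leibniz formula, the map $f\mapsto(\sigma^{|\alpha|}\partial_x^\alpha f/\alpha!)_\alpha$ turns products into convolutions in $\ell^1(\N^d;E^k)$. This gives the first item in general. It also gives the second, because the terms with $\alpha\neq0$ in $\|c\|_{k,\sigma}$ add up to at most $\sigma\sum_j\|\partial_{x_j}c\|_{k,\sigma}$. The third follows from $\|\partial_x^\alpha f\|_k\leq(3\eps^{-1/2})^{|\alpha|}\|f\|_k$. For the fourth, the sequence attached to $f$ is at distance $\mathcal O(\sigma)$ from its term $\alpha=0$, which is invertible. A Neumann series inverts it, and by the Leibniz formula the inverse is the sequence attached to $1/f$.
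\end{proof}

\begin{lemma}\label{lem:alg}
In each of $\cB$, $\cX$, $\cY$ one has $\|f_1f_2\|\lesssim\|f_1\|\|f_2\|$. Moreover, for $k\geq4$,
\begin{equation}\label{smoothing}
\sup_t\|f\|_{k,\sigma(t)}+\delta\int_0^T\|f\|_{k+1,\sigma(t)}\,dt\lesssim\|f(0)\|_{k,\sigma(0)}+\int_0^T\|\dot f\|_{k,\sigma(t)}\,dt .
\end{equation}
\end{lemma}

\begin{proof}
The claim for $\cB$ follows from Lemma \ref{lem:prod}(1), since $s\geq4$. The claims for $\cX$ and $\cY$ then follow from the Leibniz formula and $\delta\leq1$. By \eqref{dsigma} and $\dot\sigma\leq-\delta$,
\[\frac d{dt}\|f\|^{(\ell)}_{k,\sigma(t)}+\delta\sum_j\|\partial_{x_j}f\|^{(\ell-1)}_{k,\sigma(t)}\leq\|\dot f\|_{k,\sigma(t)} .\]
Integrating and letting $\ell\to\infty$ gives \eqref{smoothing}.
\end{proof}

The next lemma quantifies the effect of the Fourier truncation.

\begin{lemma}\label{lem:ref}
The derivatives of $X$ and $P$ of order $1$, $2$ and $3$ are coefficients, and so is $1/J_X$. There is a vector field $b$ such that
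\[\dv b=J_X-J_X|_{t=0},\qquad b|_{t=0}=0,\qquad b_\vv=0\ \text{ on the rigid boundaries}.\]
The functions $\dot J_X$, $\ddot J_X$, $\ur\,(DX)^t(\ddot X+g\ee)+\nabla P$, and $\partial_{t,x}^\beta(b,\partial_rb)$ for $|\beta|\leq2$, are $\mathcal O(\eps^2)$ in the norm $\sup_t\|\cdot\|_{s+1,\sqrt\eps}$.
\end{lemma}

\begin{proof}
The first sentence follows from Lemma \ref{lem:prod}(1), (3) and (4). Let $j=J_X-J_X|_{t=0}$, let $\bar j$ be its mean in $r$ and $\langle j\rangle$ its mean over $\Omega$. We set
\[b_\h=\nabla_x\Delta_x^{-1}\big(\bar j-\langle j\rangle\big),\qquad b_\vv=\int_0^r\big(j-\bar j+\langle j\rangle\big)\,dr'.\]
Then $\dv b=j$ and $b_\vv|_{r=1}=\langle j\rangle$. This mean vanishes in case (RL), where $X(t)$ is a diffeomorphism of $\overline\Omega$.

The truncation gains a factor $\eps^2$ at the cost of four derivatives, so that
\begin{equation}\label{trunc}
\big\|\partial_{t,y}^\beta(X-\uX,P-\uP)\big\|_{s+2}\lesssim\eps^2\qquad\text{for }|\beta|\leq4 .
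\end{equation}
The functions listed in the lemma vanish if $(X,P)$ is replaced by $(\uX,\uP)$, hence they are $\mathcal O(\eps^2)$ in $E^{s+1}$. They are trigonometric polynomials of degree at most $3\eps^{-1/2}$, and Lemma \ref{lem:prod}(3) concludes the proof.
\end{proof}

To compute Jacobians we introduce the vector-valued polynomial
\begin{equation}\label{defF}
\cF(\theta)=\cF(t,y,\theta):=\int_0^\theta\adj(DX+\tau D\nu)\,\nu\,d\tau=J_X\theta\,\ee+\sum_{j=2}^{d+1}c_j\theta^j .
\end{equation}
The last equality uses $\nu=DX\,\ee$, and the $c_j$ are coefficients.

\begin{lemma}\label{lem:piola}
If $\theta$ is Lipschitz on $\Omega$ and $\Phi=X+\theta\nu$, then
\[\adj(D\Phi)\,\nu=(\partial_\theta\cF)(\theta),\qquad \det D\Phi=J_X+\dv\big(\cF(\theta)\big).\]
\end{lemma}

\begin{proof}
The $j$-th component of $\adj(D\Phi)\nu$ is the determinant of $D\Phi=DX+\theta D\nu+\nu\otimes\nabla\theta$ with its $j$-th column replaced by $\nu$. The last term only adds multiples of $\nu$ to the other columns, so it can be dropped. This is the first identity. For the second, we integrate over $\tau\in[0,1]$ Piola's identity
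\begin{equation}\label{piola}
\partial_\tau\det D\Psi=\dv\big(\adj(D\Psi)\,\partial_\tau\Psi\big)
\end{equation}
with $\Psi=X+\tau\theta\nu$. It holds in the sense of distributions for Lipschitz maps, by approximation.
\end{proof}

We end with the estimate that controls the pressure.

\begin{lemma}\label{lem:proj}
Let $A$ be a symmetric, uniformly positive definite matrix of coefficients, taken at a fixed time. Each $f\in L^2(\Omega)^{d+1}$ can be written in a unique way as $f=Aw+\nabla q$ with $w\in\cH$ and $\nabla q\in\cH^\perp$. For $\eps$ small and $0\leq\sigma\leq\sqrt\eps$,
\begin{align}
\|(w,\nabla q)\|_{L^2_rH^k_x}&\lesssim\|f\|_{L^2_rH^k_x}&&(0\leq k\leq s+1),\label{proj1}\\
\|(w,\nabla q)\|_{k,\sigma}^{(\ell)}&\lesssim\|f\|_{k,\sigma}^{(\ell)}&&(k\in\{s,s+1\}).\label{proj2}
\end{align}
\end{lemma}

\begin{proof}
Existence, uniqueness and the case $k=0$ follow from the Lax--Milgram lemma in $\cH$. As $\cH$ is invariant under translations in $x$, difference quotients show that $\partial_x^\alpha(w,\nabla q)$ is the pair associated with $\partial_x^\alpha f-[\partial_x^\alpha,A]w$. This gives \eqref{proj1} by induction on $k$.

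We have $\partial_rw_\vv=-\nabla_x\cdot w_\h$ and $\partial_r\nabla_xq=\nabla_x\partial_rq$. Thus \eqref{proj1} bounds $w_\vv$ and $\nabla_xq$ in $H^1_rH^{k-1}_x\subset L^\infty_rH^{k-1}_x$. The relation
\[A_{\h\h}w_\h=f_\h-A_{\h\vv}w_\vv-\nabla_xq\]
then bounds $w_\h$ in $L^\infty_rH^{k-2}_x$, and the vertical component of the equation bounds $\partial_rq$. This proves \eqref{proj2} for $\sigma=0$. Applying it to $\partial_x^\alpha(w,\nabla q)$ and using Lemma \ref{lem:prod}(2), we find
\[\|(w,\nabla q)\|_{k,\sigma}^{(\ell)}\lesssim\|f\|_{k,\sigma}^{(\ell)}+\sigma\|w\|_{k,\sigma}^{(\ell-1)} .\]
For finite $\ell$ the last term is finite by induction, and it can be absorbed. We then let $\ell\to\infty$.
\end{proof}

\section{Large-time well-posedness}\label{S4}

Fix $M\geq1$. We consider a measurable profile $\rho$, initial leaves $\Phi_0=X(0)+\theta_0\nu(0)$ and an initial velocity $u_0$ such that
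\begin{equation}\label{data}
\|\rho-\ur\|_{L^\infty}+\big\|\big(\theta_0,\nabla\theta_0,u_0-\dot X(0)\big)\big\|_{s+1,\lambda\eps}\leq M\eps,
\end{equation}
where $\lambda\eps=\sigma(0)$. We assume the compatibility conditions
\begin{equation}\label{compat}
\theta_0=0\ \text{ on the rigid boundaries},\qquad\adj(D\Phi_0)\,u_0\in\cH .
\end{equation}
The second one says that $u_0\circ\Phi_0^{-1}$ is divergence-free and tangent to the rigid boundaries.

\subsection{Quasilinearization}

Let $\zeta^0=\cF(\theta_0)|_{t=0}$, seen as a function independent of time. By \eqref{data} and \eqref{smoothing},
\begin{equation}\label{zeta0}
\|(\zeta^0,\nabla\zeta^0)\|_{s+1,\sigma(0)}+\|\zeta^0\|_\cY+\|\nabla_x\nabla\zeta^0\|_\cB\lesssim\eps .
\end{equation}
Our unknown is a \emph{displacement} $\xi$ in the space $\cX_\cH$ of vector fields of $\cX$ with values in $\cH$. When $\|\xi\|_\cX<\delta$, we define successively $\zeta$, $\theta$, $\chi$, $\Phi$ and $V$ by
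\begin{equation}\label{ansatz}
\zeta=\xi+\zeta^0-b,\qquad \cF(\theta)+(\chi,0)=\zeta,\qquad\Phi=X+\theta\nu,\qquad V=\dot\chi/J .
\end{equation}
Here $\theta$ is the small root of the scalar equation $\cF_\vv(\theta)=\zeta_\vv$, and $J=\det D\Phi$. With $\Gamma=\ur\,(\ddot X+g\ee)$, we introduce the coefficients
\begin{gather*}
A=\frac{\ur}{J_X}(DX)^tDX,\qquad B=\frac{2\ur}{J_X}(DX)^tD\dot X,\qquad \cc=\frac{\ur\,(DX)^t\ddot\nu-(D\Gamma)^t\nu}{J_X},\\
\fa=\frac{\nu\cdot\Gamma}{J_X},\qquad F=(DX)^t(\ddot X+g\ee).
\end{gather*}
The matrix $A$ is symmetric and uniformly positive definite. By Lemma \ref{lem:ref}, $\fa=-\partial_r\uP/J_X+\mathcal O(\eps^2)$, so in case (FS) it has a positive lower bound on $r=1$. We also set
\begin{equation}\label{f0}
f_0=-(\rho-\ur)F-\zeta^0_\vv\,\cc-\nabla(\fa\zeta^0_\vv),\qquad\text{so that}\quad[f_0]\lesssim\eps .
\end{equation}

\begin{lemma}\label{lem:quasi}
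For $\eps$ small, \eqref{ansatz} is well defined on the ball $\|\xi\|_\cX<\delta$ of $\cX_\cH$. The pair $(\Phi,V)$ satisfies the first equation of \eqref{SL} and the conditions on the rigid boundaries. Moreover
\begin{equation}\label{expansion}
\rho\,(D\Phi)^t(\Dt^2\Phi+g\ee)+\nabla(P-\fa\xi_\vv)=A\ddot\xi+B\dot\xi+\xi_\vv\cc-f_0-\cN(\xi),
\end{equation}
where $\cN$ extends to a holomorphic map from the complexified ball into $\cB$, with
\begin{equation}\label{quadratic}
\|\cN(\xi)\|_\cB\lesssim(\eps+\|\xi\|_\cX)^2 .
\end{equation}
\end{lemma}

\begin{proof}
We allow $\xi$ to be complex and set $\mu=\eps+\|\xi\|_\cX\leq2\delta$. Since $\partial_r\xi_\vv=-\nabla_x\cdot\xi_\h$, we have $\zeta_\vv=\mathcal O_\cY(\mu)$. The equation for $\theta$ reads
\[\theta=J_X^{-1}\Big(\zeta_\vv-\sum_{j\geq2}c_{j,\vv}\,\theta^j\Big).\]
Its right-hand side is a contraction on a small ball of the algebra $\cY$. The fixed point is holomorphic in $\xi$, as a uniform limit of polynomials, and
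\begin{equation}\label{theta}
\theta=\zeta_\vv/J_X+\mathcal O_\cY(\mu^2),\qquad\chi=\zeta_\h+\mathcal O_\cX(\mu^2).
\end{equation}
On the rigid boundaries $\zeta_\vv=0$, hence $\theta=0$ and $\Phi=X$. By Lemma \ref{lem:piola} and $\dv\xi=0$,
\begin{equation}\label{Jformula}
J=J_X+\dv\zeta-\nabla_x\cdot\chi=J_X|_{t=0}+\dv\zeta^0-\nabla_x\cdot\chi .
\end{equation}
Thus $J=J_X+\mathcal O_\cB(\mu)$ is invertible in $\cB$, and $\dot J=-\nabla_x\cdot\dot\chi=-\nabla_x\cdot(JV)$ as claimed.

In the rest of the proof $\mathcal O$ stands for $\mathcal O_\cB$. Second derivatives in $x$ cost a factor $1/\delta$. Since $\mu/\delta\leq2$, it follows from \eqref{zeta0}, \eqref{theta} and \eqref{Jformula} that
\[\dot J=\mathcal O(\mu),\qquad \nabla_xJ=\mathcal O(1),\qquad\nabla_x^2\Phi=\mathcal O(1).\]
Differentiating $V=\dot\chi/J$, we deduce
\begin{equation}\label{Vexp}
V=\dot\xi_\h/J_X+\mathcal O(\mu^2),\qquad\dot V=\ddot\xi_\h/J_X+\mathcal O(\mu^2),\qquad\nabla_xV=\mathcal O(\mu).
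\end{equation}
Now
\begin{equation}\label{accel}
\Dt^2\Phi=\ddot\Phi+2V\cdot\nabla_x\dot\Phi+(\dot V+V\cdot\nabla_xV)\cdot\nabla_x\Phi+(V\otimes V):\nabla_x^2\Phi .
\end{equation}
The terms containing $V$ twice are $\mathcal O(\mu^2)$. Using $DX\,\ee=\nu$ and $\dot J_X,\ddot J_X=\mathcal O(\eps^2)$, we obtain
\[\Dt^2\Phi=\ddot X+J_X^{-1}\big(DX\,\ddot\xi+2D\dot X\,\dot\xi+\zeta_\vv\ddot\nu\big)+\mathcal O(\mu^2).\]
On the other hand $D\Phi=DX+D(\theta\nu)$ with $D(\theta\nu)=\mathcal O(\mu)$, and by \eqref{theta}
\[\big(D(\theta\nu)\big)^t\Gamma=\nabla(\theta\,\nu\cdot\Gamma)-\theta\,(D\Gamma)^t\nu=\nabla(\fa\zeta_\vv)-J_X^{-1}\zeta_\vv(D\Gamma)^t\nu+\mathcal O(\mu^2).\]
Since $(DX)^t\Gamma=-\nabla P+\mathcal O(\eps^2)$, these expansions give
\[\ur\,(D\Phi)^t(\Dt^2\Phi+g\ee)=-\nabla P+\nabla(\fa\zeta_\vv)+A\ddot\xi+B\dot\xi+\zeta_\vv\cc+\mathcal O(\mu^2).\]
Replacing $\ur$ by $\rho$ on the left adds $(\rho-\ur)F+\mathcal O(\eps\mu)$. Finally $\zeta_\vv=\xi_\vv+\zeta_\vv^0+\mathcal O_\cY(\eps^2)$. This proves \eqref{quadratic} for the map $\cN$ defined by \eqref{expansion}. This map is built from $\xi$ and $\theta$ by bounded linear maps, products and one inversion, so it is holomorphic.
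\end{proof}

We next express the initial conditions in terms of $\xi$. If $\xi(0)=0$, then $\theta(0)=\theta_0$. Differentiating \eqref{ansatz} in time, and using Lemma \ref{lem:piola} and $\adj(D\Phi)(V\cdot\nabla_x\Phi)=(JV,0)$, we get
\[\dot\xi=\dot b+(\partial_t\cF)(\theta)+\adj(D\Phi)\big(u-\dot X-\theta\dot\nu\big).\]
Hence $u(0)=u_0$ if and only if $\dot\xi(0)=w$, where
\begin{equation}\label{defw}
w:=\Big(\dot b+(\partial_t\cF)(\theta_0)+\adj(D\Phi_0)\big(u_0-\dot X-\theta_0\dot\nu\big)\Big)\Big|_{t=0}.
\end{equation}
By \eqref{data}, $\|w\|_{s+1,\sigma(0)}\lesssim\eps$.

Moreover \eqref{compat} implies $w\in\cH$. To see this, differentiate in time the identity
\[\det D(X+\theta_0\nu)=J_X+\dv(\cF(\theta_0))\]
and use \eqref{piola}. This shows that $w-\adj(D\Phi_0)u_0$ is divergence-free. Its vertical component does not involve $\partial_r\theta_0$. It vanishes on the rigid boundaries, because there $b_\vv=\theta_0=0$ and the vectors $\dot X$ and $\partial_{x_j}\Phi_0$ are horizontal.

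\subsection{Energy estimates}

With $p=P-\fa\xi_\vv+q$, Lemma \ref{lem:quasi} reduces \eqref{SL} to the problem
\begin{equation}\label{lin}
\left\{\begin{array}{l}
A\ddot\xi+B\dot\xi+\xi_\vv\cc+\nabla q=f,\qquad\xi(t)\in\cH,\\[2pt]
q=\fa\xi_\vv\ \text{ on $r=1$, in case (FS)},\\[2pt]
(\xi,\dot\xi)|_{t=0}=(0,w),
\end{array}\right.
\end{equation}
with $f=f_0+\cN(\xi)$. In this subsection $f$ and $w\in\cH$ are arbitrary. We set
\[\eta=\xi_\vv|_{r=1}=-\nabla_x\cdot\int_0^1\xi_\h\,dr,\qquad a=\fa|_{r=1},\qquad\Xi=(\xi,\dot\xi,\eta).\]
We regard $\eta$ and $a$ as functions on $\Omega$ which do not depend on $r$. In case (RL), $\eta=0$. In both cases the first two lines of \eqref{lin} mean that
\begin{equation}\label{lin2}
A\ddot\xi+B\dot\xi+\xi_\vv\cc+\nabla(a\eta)-f\in\cH^\perp .
\end{equation}
The first estimate has no loss of derivative.

\begin{lemma}\label{lem:energy}
Assume that $w\in E^k$ and $f\in C([0,T];E^k)$ for every $k$. Then \eqref{lin} has a unique solution such that $\xi\in C^2([0,T];E^k)$ for every $k$. For $k\in\{s,s+1\}$ it satisfies
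\[\|\Xi(t)\|_k\lesssim\|w\|_k+\int_0^t\|f\|_k\,dt' .\]
\end{lemma}

\begin{proof}
Let $e=\|\Xi\|_{L^2_rH^k_x}$. By \eqref{lin2} and \eqref{proj1},
\begin{equation}\label{acc}
\|(\ddot\xi,\nabla q)\|_{L^2_rH_x^{k-1}}\lesssim e+\|f\|_k .
\end{equation}
For $|\alpha|\leq k$, we apply $\partial_x^\alpha$ to \eqref{lin2} and test against $\partial_x^\alpha\dot\xi\in\cH$. By the formula for $\eta$,
\[\int_\Omega\nabla(a\,\partial_x^\alpha\eta)\cdot\partial_x^\alpha\dot\xi=\int_{\T^d}a\,\partial_x^\alpha\eta\,\partial_x^\alpha\dot\eta .\]
The commutator $\nabla[\partial_x^\alpha,a]\eta$ contains at most $k$ derivatives of $\eta$, and $[\partial_x^\alpha,A]\ddot\xi$ is controlled by \eqref{acc}. Therefore
\[\frac d{dt}\sum_{|\alpha|\leq k}\Big(\int_\Omega\big(|\partial_x^\alpha\xi|^2+A\,\partial_x^\alpha\dot\xi\cdot\partial_x^\alpha\dot\xi\big)+\int_{\T^d}a\,|\partial_x^\alpha\eta|^2\Big)\lesssim e\,(e+\|f\|_k).\]
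The sum is equivalent to $e^2$, by the Taylor sign condition in case (FS). Gronwall's lemma gives the required bound on $e$.

For the $L^\infty_r$ part of the norm we argue as in Lemma \ref{lem:proj}. By \eqref{acc}, the functions $\xi_\vv$, $\dot\xi_\vv$, $\ddot\xi_\vv$ and $\nabla_xq$ are $\mathcal O(e+\|f\|_k)$ in $H^1_rH_x^{k-2}\subset L^\infty_rH_x^{k-2}$. For almost every $r$, the horizontal part of \eqref{lin},
\[A_{\h\h}\ddot\xi_\h+B_{\h\h}\dot\xi_\h=f_\h-A_{\h\vv}\ddot\xi_\vv-B_{\h\vv}\dot\xi_\vv-\xi_\vv\cc_\h-\nabla_xq,\]
is a linear ordinary differential equation in $H^{k-2}_x$. It gives the bound on $(\xi_\h,\dot\xi_\h)$ in $L^\infty_rH_x^{k-2}$. Uniqueness follows from the estimate.

For existence, replace $\cH$ in \eqref{lin2} by its closed subspace of fields with $x$-frequencies at most $K$, and truncate $w$ accordingly. On this subspace $\xi\mapsto\nabla(a\eta)$ is bounded in $L^2$, so we have a linear ordinary differential equation in a Hilbert space. The subspace is stable under $\nabla_x$, and the coefficients are smooth in $x$. The above bounds on $e$ and $\ddot\xi$ therefore hold for every $k$, with constants depending on $k$ and $\eps$ but not on $K$. A weak limit as $K\to\infty$ solves \eqref{lin2}. By that equation it is of class $C^2$ with values in every $L^2_rH^k_x$. The argument of the previous paragraph then shows that it is of class $C^2$ with values in every $E^k$.
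\end{proof}

The second estimate converts the decrease of the radius into a gain of derivatives.

\begin{lemma}\label{lem:analytic}
One can choose $L$, depending only on the reference flow, $T$, $g$ and $s$, so that the solution of \eqref{lin} satisfies
\[\|\xi\|_\cX\lesssim\Theta:=\|w\|_{s+1,\sigma(0)}+[f].\]
\end{lemma}

\begin{proof}
The field $\partial_x^\alpha\xi$ solves \eqref{lin2} with the source
\[f^\alpha=\partial_x^\alpha f-[\partial_x^\alpha,A]\ddot\xi-[\partial_x^\alpha,B]\dot\xi-[\partial_x^\alpha,\cc]\xi_\vv-\nabla[\partial_x^\alpha,a]\eta .\]
For finite $\ell$, define
\[\cG(t,\sigma)=\sum_{|\alpha|\leq\ell}\frac{\sigma^{|\alpha|}}{\alpha!}\Big(\|\partial_x^\alpha w\|_{s+1}+\int_0^t\|f^\alpha\|_{s+1}\,dt'\Big).\]
By Lemma \ref{lem:energy} and \eqref{dsigma},
\[\|\Xi\|_{s+1,\sigma}^{(\ell)}\lesssim\cG,\qquad\|\Xi\|_{s+2,\sigma}^{(\ell-1)}\lesssim\cG+\partial_\sigma\cG .\]
By \eqref{lin2} and \eqref{proj2}, for $k\in\{s,s+1\}$ and any order $\ell'\leq\infty$,
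\begin{equation}\label{acc2}
\|\ddot\xi\|_{k,\sigma}^{(\ell')}\lesssim\|f\|_{k,\sigma}+\|\Xi\|_{k+1,\sigma}^{(\ell')} .
\end{equation}
Together with Lemma \ref{lem:prod}(2), these inequalities yield
\[\partial_t\cG\leq C\|f\|_{s+1,\sigma}+C\sigma\Big(\|\ddot\xi\|^{(\ell-1)}_{s+1,\sigma}+\|\Xi\|^{(\ell-1)}_{s+2,\sigma}\Big)\leq C_*\big(\|f\|_{s+1,\sigma}+\cG+\sigma\,\partial_\sigma\cG\big).\]
This holds for all $\sigma\leq\sqrt\eps$, so $C_*$ does not depend on $L$. We take $L=C_*$. By \eqref{sigma},
\[\frac d{dt}\cG(t,\sigma(t))+\delta\,\partial_\sigma\cG\leq C_*\big(\|f\|_{s+1,\sigma(t)}+\cG\big).\]
We apply Gronwall's lemma and let $\ell\to\infty$:
\[\sup_t\|\Xi\|_{s+1,\sigma(t)}+\delta\int_0^T\|\Xi\|_{s+2,\sigma(t)}\,dt\lesssim\Theta .\]
This bounds $\xi$, $\dot\xi$, $\nabla_x\xi$ and $\nabla_x\dot\xi$ in $\cB$, and \eqref{acc2} then bounds $\ddot\xi$. Finally, since $\xi(0)=0$, \eqref{smoothing} gives
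\[\|\delta\nabla_x^2\xi\|_\cB\lesssim\delta\int_0^T\|\dot\xi\|_{s+2,\sigma(t)}\,dt\lesssim\Theta .\qedhere\]
\end{proof}

\subsection{Large-time well-posedness for rough density profiles}

We can now state and prove our first result.

\begin{theorem}\label{thm:wp}
Let $s\geq4$, $M\geq1$, and let $(\ur,\uX,\uP)$ be a reference flow on $[0,T]$. There exist $\lambda,C,\eps_0>0$ such that the following holds for $0<\eps\leq\eps_0$.

For any $\rho\in L^\infty(0,1)$ and any $(\Phi_0,u_0)$ satisfying \eqref{data} and \eqref{compat}, system \eqref{SL} has a tangentially analytic solution on $[0,T]$ with $(\Phi,u)|_{t=0}=(\Phi_0,u_0)$. It is the only such solution, up to adding a function of time to $p$ in case (RL). Each $\Phi(t)$ is a bi-Lipschitz embedding, and
\begin{equation}\label{first}
\sup_{t\in[0,T]}\big\|\big(\Phi-\uX,\ D\Phi-D\uX,\ V,\ u-\uu,\ \nabla p-\nabla\uP\big)\big\|_s\leq C\eps .
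\end{equation}
\end{theorem}

\begin{proof}
\emph{Existence.} Let $L$ be given by Lemma \ref{lem:analytic} and $w$ by \eqref{defw}. Let $\mathcal T(\xi)$ be the solution of \eqref{lin} with $f=f_0+\cN(\xi)$. The map $\mathcal T$ is holomorphic on the complex ball of radius $\delta$ of $\cX_\cH$, and it preserves real fields. By Lemmas \ref{lem:quasi} and \ref{lem:analytic}, \eqref{f0} and the inequality $[f]\leq\delta^{-1}\|f\|_\cB$,
\[\|\mathcal T(\xi)\|_\cX\leq C_1\eps+C_1\delta^{-1}(\eps+\|\xi\|_\cX)^2 .\]
Here the second term bounds the contribution of $\cN$, and $C_1\geq1$ does not depend on $\delta$. We choose
\[R=2C_1\eps,\qquad\delta=18\,C_1R .\]
By \eqref{sigma}, $\sigma(0)=\lambda\eps$ with $\lambda$ independent of $\eps$. The standing assumption $\sigma(0)\leq\sqrt\eps$ thus holds for small $\eps$.

With these choices $\mathcal T$ maps the closed ball of radius $R$ into the ball of radius $\frac{13}{18}R$. Cauchy's estimate on the ball of radius $2R$ bounds its Lipschitz constant on the ball of radius $R$ by $C_1\delta^{-1}(3R)^2/R=1/2$. Hence $\mathcal T$ has a real fixed point $\xi$, and
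\begin{equation}\label{fixed}
\|\xi\|_\cX\lesssim\eps,\qquad\|\cN(\xi)\|_\cB\lesssim\eps^2 .
\end{equation}

Then \eqref{ansatz} and $p=P-\fa\xi_\vv+q$ define a solution of \eqref{SL} with the prescribed data. It is tangentially analytic, with any $\sigma_1<\delta$. Estimate \eqref{first} follows from \eqref{trunc}, \eqref{theta} and \eqref{Vexp}, and from \eqref{lin} for $\nabla q$. The maps $\uX(t)$ are uniformly bi-Lipschitz, while $\Phi-\uX$ has Lipschitz constant $\mathcal O(\eps)$ and its vertical component vanishes on the rigid boundaries. So $\Phi(t)$ is a bi-Lipschitz embedding which does not cross these boundaries.

\emph{Uniqueness.} Let $(\Phi',V',p')$ be another tangentially analytic solution with the same data. Set $\chi'=\int_0^tJ'V'\,dt'$ and $\xi'=\cF(\theta')+(\chi',0)+b-\zeta^0$. By Lemma \ref{lem:piola} and the first equation of \eqref{SL}, $\xi'(t)\in\cH$.

Suppose that the two solutions agree on $[0,t_0]$ with $0\leq t_0<T$. At time $t_0$, the field $z=\ddot\xi'-\ddot\xi\in\cH$ equals $\adj(D\Phi)$ times the difference of the two accelerations \eqref{accel}. Hence
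\[\rho J^{-1}(D\Phi)^tD\Phi\,z=\nabla(p-p')\in\cH^\perp,\]
and testing against $z$ gives $z=0$.

All the above estimates remain valid on an interval $[t_0,t_0+\tau]$, for any positive solution of $\dot\sigma=-(L\sigma+\delta)$ smaller than the previous one. We start it from a value $\sigma(t_0)$ smaller than the radii of both solutions. By continuity in time, for small $\tau$ both $\xi$ and $\xi'$ have norm at most $R$ in the corresponding space $\cX$, and $\theta'$ is the small root in \eqref{ansatz}. Their difference solves \eqref{lin2} with source $\cN(\xi')-\cN(\xi)$ and zero data at $t_0$. The contraction estimate shows that it vanishes. Thus the solutions agree beyond $t_0$, and therefore on $[0,T]$.
\end{proof}

\section{Convergence estimate}\label{S5}

From now on $\eps=1/N$. Let $r_i=(i-\frac12)/N$ be the midpoint of $I_i$. We set
\[\rho^N=\ur(r_i)\quad\text{and}\quad S(r)=r-r_i\quad\text{on }I_i,\qquad\Sigma(r)=\int_0^rS(r')\,dr' .\]
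The sawtooth $S$ has zero mean on each $I_i$. Hence $|S|\leq\eps$, $|\Sigma|\leq\eps^2$ and $\Sigma(0)=\Sigma(1)=0$.

We say that \emph{the vorticity of the reference flow is tangent to its leaves} if $d=1$, or if $d=2$ and
\begin{equation}\label{PV}
\operatorname{curl}_x\big((D\uX)^t\uu\big)_\h=0\qquad\text{at }t=0 .
\end{equation}
Where $\ur'\neq0$, this is the vanishing of Ertel's potential vorticity.

\subsection{Consistency}

We first construct the layered data. In this construction all functions are evaluated at $t=0$. Let $\mm$ be the Fourier truncation of $(D\uX)^t\uu$ to the modes $|k|\leq\eps^{-1/2}$, and let
\[\omega=\partial_r\mm_\h-\nabla_x\mm_\vv,\qquad\mm^N=\mm-\Big(\int_{r_i}^r\omega\,dr',\,0\Big)\quad\text{on }\T^d\times I_i .\]
This moves the tangential vorticity $\omega$ onto the interfaces. With $G=J_X^{-1}(DX)^tDX$, Lemma \ref{lem:proj} gives $\mm^N=Gv+\nabla\pi$ with $v\in\cH$ and $\nabla\pi\in\cH^\perp$. Our data are
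\begin{equation}\label{Ndata}
\rho=\rho^N,\qquad\Phi_0=X(0),\qquad u_0^N=J_X^{-1}DX\,v .
\end{equation}

\begin{lemma}\label{lem:data}
The data \eqref{Ndata} satisfy \eqref{compat}, and
\[\|\rho^N-\ur\|_{L^\infty}+\|u_0^N-\dot X(0)\|_{s+1,\sqrt\eps}\lesssim\eps .\]
The velocity $u^N_0$ is Lipschitz in each layer. If the vorticity of the reference flow is tangent to its leaves, then $u_0^N\circ\Phi_0^{-1}$ is irrotational in each layer.
\end{lemma}

\begin{proof}
We have $\adj(DX)u_0^N=v\in\cH$, which is \eqref{compat}. So the field $w=\dot b+\adj(DX)(u^N_0-\dot X)$ of \eqref{defw} lies in $\cH$. Since $G\adj(DX)=(DX)^t$,
\begin{equation}\label{weq}
Gw+\nabla\pi=(\mm^N-\mm)+\big(\mm-(DX)^t\dot X+G\dot b\big).
\end{equation}
In the norm $\|\cdot\|_{s+1,\sqrt\eps}$, the first term on the right is $\mathcal O(\eps)$. The second is $\mathcal O(\eps^2)$, as in the proof of Lemma \ref{lem:ref}. The estimate follows from \eqref{proj2}.

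All $x$-derivatives of $v$ and $\nabla\pi$ are bounded, so $v_\vv$ and $\nabla_x\pi$ are Lipschitz on $\Omega$. The relation $G_{\h\h}v_\h=\mm^N_\h-G_{\h\vv}v_\vv-\nabla_x\pi$ shows that $v_\h$ is Lipschitz in each layer.

Finally, the pull-back by $\Phi_0$ of the velocity one-form is $(DX)^tu_0^N=\mm^N-\nabla\pi$. In the $i$-th layer we have $\partial_r\mm^N_\h-\nabla_x\mm^N_\vv=0$ and, if $d=2$, $\operatorname{curl}_x\mm_\h^N=\operatorname{curl}_x\mm_\h|_{r=r_i}$. The latter vanishes under \eqref{PV}, because truncation commutes with derivatives.
\end{proof}

For these data $\zeta^0=0$, and both $w$ and $f_0$ have size $\eps$. We now solve the linear problem \eqref{lin} up to $\mathcal O(\eps^2)$. For $Y(t,y)\in\R^d$, define the corrector
\[\mathcal C[Y]=\big(\partial_r(\Sigma Y),\,-\Sigma\,\nabla_x\cdot Y\big).\]
It is divergence-free and its vertical component vanishes at $r=0$ and $r=1$. In the rest of this section, $\mathcal O$ refers to the norm of $E^s$, uniformly in time.

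\begin{lemma}\label{lem:cons}
There exists $Y$, smooth in $x$, with $Y|_{t=0}=0$ and $\partial_t^j(Y,\nabla Y)=\mathcal O(1)$ for $j\leq2$, such that $\xi^1=\mathcal C[Y]$ solves \eqref{lin} with a source $f_0+\mathcal O(\eps^2)$ and an initial velocity $w+\mathcal O(\eps^2)$.
\end{lemma}

\begin{proof}
If $Y$, a scalar function $z$ and their gradients are $\mathcal O(1)$, then
\begin{equation}\label{saw}
\mathcal C[Y]=S\,(Y,0)+\mathcal O(\eps^2),\qquad Sz\,\ee=\nabla(\Sigma z)+\mathcal O(\eps^2),\qquad\nabla(\Sigma z)\in\cH^\perp .
\end{equation}
Thus a vertical sawtooth is absorbed by the pressure, and only horizontal components have to be matched.

By Taylor's formula, $f_0=S\ur'F+\mathcal O(\eps^2)$ and $\mm^N-\mm=-S\,(\omega,0)+\mathcal O(\eps^2)$. We define $Y$ by the ordinary differential equation, pointwise in $y$,
\[A_{\h\h}\ddot Y+B_{\h\h}\dot Y=\ur'F_\h,\qquad Y|_{t=0}=0,\qquad\dot Y|_{t=0}=-G_{\h\h}^{-1}\omega .\]
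The matrices and data in this equation are $\mathcal O(1)$ together with their gradients, and Gronwall's lemma gives the bounds on $Y$. By \eqref{saw},
\[A\ddot\xi^1+B\dot\xi^1+\xi^1_\vv\cc-f_0=Sz\,\ee+\mathcal O(\eps^2),\qquad z=A_{\vv\h}\ddot Y+B_{\vv\h}\dot Y-\ur'F_\vv .\]
So $(\xi^1,q^1)$ with $q^1=-\Sigma z$ solves the first line of \eqref{lin} with a source $f_0+\mathcal O(\eps^2)$. The second line holds since $q^1=\xi^1_\vv=0$ on $r=1$.

In the same way, \eqref{weq} and \eqref{saw} show that $G(w-\dot\xi^1(0))$ is the sum of an element of $\cH^\perp$ and a term $\mathcal O(\eps^2)$. By \eqref{proj2}, $w-\dot\xi^1(0)=\mathcal O(\eps^2)$.
\end{proof}

\subsection{Convergence}

We come to the principal result.

\begin{theorem}\label{thm:conv}
Let $d\in\{1,2\}$, $s\geq4$, and let $(\ur,\uX,\uP)$ be a reference flow on $[0,T]$, with a free surface or a rigid lid. There exist $N_0$ and $C$ such that the following holds for $N\geq N_0$.
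\begin{enumerate}
\item The data \eqref{Ndata} launch a unique tangentially analytic solution $(\Phi^N,V^N,p^N)$ of \eqref{SL} on $[0,T]$. It is an $N$-layer flow with analytic interfaces, and it satisfies \eqref{first} with $\eps=1/N$.
\item For all $t\in[0,T]$, all $r\in[0,1]$ and all $i\in\{1,\dots,N\}$,
\[\big\|(\Phi^N-\uX)(t,\cdot,r)\big\|_{H^{s-2}_x}+\big\|(u^N-\uu)(t,\cdot,r_i)\big\|_{H^{s-2}_x}\leq\frac C{N^2}.\]
\item If the vorticity of the reference flow is tangent to its leaves, in particular if $d=1$, then the $N$-layer flow is irrotational in each layer at all times. Otherwise no sequence of $N$-layer flows with irrotational layers satisfies \eqref{first} with $\eps\to0$.
\end{enumerate}
\end{theorem}

\begin{proof}
We drop the superscript $N$ on the unknowns.

\emph{First item.} By Lemma \ref{lem:data} there is $M$, independent of $\lambda$, such that \eqref{data} holds as soon as $\lambda\eps\leq\sqrt\eps$. Thus Theorem \ref{thm:wp} applies for large $N$. It remains to check that $V$ and $u$ are Lipschitz with respect to $r$ in each layer. No uniformity in $N$ is needed here.

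We have $\partial_r\zeta_\vv=-\nabla_x\cdot\xi_\h-\partial_rb_\vv$. Hence $\partial_t^j\partial_x^\alpha\zeta_\vv$ is Lipschitz in $y$ for $j\leq2$ and all $\alpha$, uniformly in time. The same is then true of $\theta$ and $\Phi$. Also $\nabla_xp$ is Lipschitz in $y$, because the $x$-derivatives of $\nabla p$ are bounded. By \eqref{accel}, in a given layer the horizontal components of the momentum equation can be written as
\[\Dt V=Q(t,y,V),\]
where $Q$ is a quadratic polynomial in $V$ whose coefficients are Lipschitz in $y$. For almost all $r,r'$ in this layer, the difference $\Delta=V(\cdot,r)-V(\cdot,r')$ therefore satisfies
\[\big|(\partial_t+V(\cdot,r)\cdot\nabla_x)\Delta\big|\leq C_N\big(|\Delta|+|r-r'|\big),\]
since $\nabla_xV$ is bounded. At $t=0$ we have $|\Delta|\leq C_N|r-r'|$ by Lemma \ref{lem:data}, and Gronwall's lemma propagates this bound. So $V$ and $u=\Dt\Phi$ are Lipschitz in each layer.

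\emph{Second item.} By \eqref{fixed} and Lemma \ref{lem:cons}, $\xi-\xi^1$ solves \eqref{lin} with a source and an initial velocity which are both $\mathcal O(\eps^2)$. Lemma \ref{lem:energy} with $k=s$ gives $(\xi-\xi^1,\dot\xi-\dot\xi^1)=\mathcal O(\eps^2)$. By \eqref{saw},
\[(\xi_\vv,\dot\xi_\vv)=\mathcal O(\eps^2),\qquad\dot\xi_\h=S\dot Y+\mathcal O(\eps^2).\]
From \eqref{theta}, \eqref{Vexp} and \eqref{trunc} we conclude that
\begin{equation}\label{second}
\Phi=\uX+\mathcal O(\eps^2),\qquad u=\uu+S\,J_X^{-1}\,\dot Y\cdot\nabla_xX+\mathcal O(\eps^2).
\end{equation}
These bounds hold in $L^\infty_rH^{s-2}_x$. As $\Phi$ is continuous on $\overline\Omega$, $u$ is continuous in each layer and $S(r_i)=0$, the second item follows.

\emph{Third item.} In a given layer let $\varphi_t$ be the flow of $(V,0)$, which is bi-Lipschitz, and let $\Psi=\Phi\circ\varphi_t$. Then $\dot\Psi=u\circ\varphi_t$ is Lipschitz. The density is constant in the layer, so \eqref{SL} gives Weber's formula
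\[\partial_t\big((D\Psi)^t\dot\Psi\big)=\nabla\Big(\tfrac12|\dot\Psi|^2-g\Psi_\vv-\frac{p\circ\varphi_t}{\ur(r_i)}\Big).\]
Closed bounded one-forms remain closed under bi-Lipschitz changes of variables. So the irrotationality given by Lemma \ref{lem:data} persists for all times.

Conversely, if $d=2$ and the layers are irrotational, then $\operatorname{curl}_x((D\Phi)^tu)_\h=0$ on $\Omega$. Passing to the limit with \eqref{first} yields \eqref{PV}.
\end{proof}

\begin{remark}
By \eqref{second}, the averages of the velocity over the intervals $I_i$ also converge at the rate $1/N^2$. The rate $1/N$ for the velocity in $L^\infty(\Omega)$ is attained whenever the initial tangential vorticity is not identically zero.
\end{remark}

\begin{remark}
The profile $\ur$ may be constant. Smooth homogeneous Euler flows in the periodic two-dimensional channel are global in time. Hence each of them is, on every bounded time interval, the uniform limit of exact piecewise potential flows, whose vorticity is carried by $N-1$ analytic vortex sheets.
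\end{remark}

\section{Optimality of the radius of analyticity}\label{S6}

Let $d=1$, and let $g>0$ in case (FS). We take as reference flow the shear flow
\[\uX=(x+tU(r),\,r),\qquad\uP=g\int_r^1\ur(r')\,dr',\]
with $U$ not constant. Write $\rho_i=\ur(r_i)$ and $U_i=U(r_i)$. The velocity \eqref{Ndata} is then the steady layered shear $u_0^N=(U_i,0)$.

\begin{theorem}\label{thm:sharp}
Let $0<\lambda<\frac T2\max|U'|$. For every large $N$ and every $\kappa>0$, there is a solution of \eqref{euler} on $[0,T]$, made of $N$ irrotational layers of densities $\rho_i$, with the following properties.
\begin{enumerate}
\item Its data $\Phi_0=(x,r+\theta_0)$ and $u_0$ satisfy \eqref{compat} and
$\|(\theta_0,\nabla\theta_0,u_0-u_0^N)\|_{s+1,\lambda/N}\leq\kappa$.
\item Its interfaces, including the free surface if any, are graphs. For $t<T$ they are analytic, and so are the traces of the velocity on them.
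\item At time $T$, one of the interfaces is not in $H^3(\T)$, or one of these traces is not in $H^2(\T)$.
\end{enumerate}
\end{theorem}

\begin{proof}
In this proof constants may depend on $N$.

\emph{Step 1: reduction to the interfaces.} The $i$-th interface is $z=i/N+\eta_i(t,x)$. Here $1\leq i\leq N-1$ in case (RL), and $1\leq i\leq N$ in case (FS), where we set $\rho_{N+1}=U_{N+1}=0$. The velocity in the $i$-th layer is $\mathbf u=(U_i,0)+\nabla\phi_i$, with $\phi_i$ periodic and harmonic. Let $\llbracket f\rrbracket_i$ be the trace from below minus the trace from above on the $i$-th interface, and let $\psi_i=\llbracket\rho\phi\rrbracket_i$. By Bernoulli's law, the Euler equations are equivalent to
\begin{equation}\label{zak}
\dot\eta_i=\mathbf u\cdot(-\partial_x\eta_i,1),\qquad\dot\psi_i=\big\llbracket\rho\big(\mathbf u_\vv\dot\eta_i-\tfrac12|\mathbf u|^2-g\eta_i\big)\big\rrbracket_i\quad\text{modulo constants}.
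\end{equation}
We take $W=(\eta_i,\psi_i)_i$ with zero mean. The velocity is recovered from $W$ by requiring that its normal component be continuous at the inner interfaces and vanish on the rigid boundaries.

Let $W$ be small in $H^2$. Let $\theta$ be the piecewise harmonic function on $\Omega$ which equals $\eta_i$ on $r=i/N$ and vanishes on the rigid boundaries. Then $\nabla\theta$ is piecewise $H^{3/2}$. After the change of variables $z=r+\theta$, the problem for $\phi$ reads
\[\nabla\phi+f\in\cH,\qquad\llbracket\rho\phi\rrbracket_i=\psi_i .\]
Here $\nabla\phi$ is the piecewise gradient, and $f$ is affine in $\nabla\phi$, analytic in $\nabla\theta$, and zero when $\nabla\theta=0$. For given $f$, this flat transmission problem is solved by the Lax--Milgram lemma, applied to $\rho\phi$ minus a lifting of its jumps. Elliptic regularity bounds $\nabla\phi$ in piecewise $H^{3/2}$ by the same norm of $f$ and by $\|\psi\|_{H^2}$.

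Piecewise $H^{3/2}$ is an algebra, so a Neumann series shows that the flattened velocity is a holomorphic function of $W\in H^2$ with values in this space. Its traces are in $H^1$. Hence \eqref{zak} has the form
\[\dot W=\Lambda W+\mathcal Q(W),\]
where $\Lambda$ is a matrix Fourier multiplier and $\mathcal Q$ is holomorphic near $0$ from $H^2$ to $H^1$. The map $\mathcal Q$ vanishes to second order at $0$ and commutes with translations.

\emph{Step 2: the linear part.} We have $\Lambda(-k)=\overline{\Lambda(k)}$. As $k\to+\infty$, the coupling between distinct interfaces is exponentially small. Inserting potentials proportional to $e^{ikx\pm k(z-i/N)}$ on both sides of the $i$-th interface, we find that $\Lambda(k)/k$ converges to the block diagonal matrix with blocks
\[\begin{pmatrix}-\mathrm i\,\bar U_i&1/m_i\\ m_i\gamma_i^2&-\mathrm i\,\bar U_i\end{pmatrix},\]
where
\[m_i=\rho_i+\rho_{i+1},\qquad\bar U_i=\frac{\rho_iU_i+\rho_{i+1}U_{i+1}}{m_i},\qquad\gamma_i=\frac{\sqrt{\rho_i\rho_{i+1}}}{m_i}\,|U_{i+1}-U_i| .\]
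The eigenvalues of these blocks have real parts $\pm\gamma_i$, and $N\max_i\gamma_i\to\frac12\max|U'|$ as $N\to\infty$. For large $N$ we can thus choose $\gamma$, distinct from every $\gamma_i$, such that
\[\frac{\lambda}{NT}<\gamma<\max_i\gamma_i .\]
Let $\Pi_\pm(k)$ be the spectral projectors of $\Lambda(k)-\gamma|k|$ onto the half-planes $\pm\operatorname{Re}>0$. By the convergence of $\Lambda(k)/k$, there are $k_0\in\N$ and $c>0$ such that
\begin{equation}\label{dicho}
\Pi_+(k)\neq0,\qquad\big|e^{\mp t(\Lambda(k)-\gamma|k|)}\Pi_\pm(k)\big|\leq Ce^{-c|k|t}\qquad\text{for }|k|\geq k_0,\ t\geq0 .
\end{equation}
We restrict ourselves to $2\pi/k_0$-periodic functions of zero mean. This class is preserved by $\mathcal Q$.

\emph{Step 3: the nonlinear part.} Let $|W|_{m,\tau}=\|e^{\tau|\partial_x|}W\|_{H^m}$. Uniformly in $\tau\geq0$, this norm is equivalent to $\sum_\pm\|W(\cdot\pm\mathrm i\tau)\|_{H^m}$. Translation invariance gives $\partial_x\mathcal Q(W)=\mathcal Q'(W)\partial_xW$. By analytic continuation, $\mathcal Q$ also commutes with complex translations. Therefore, if $W_1$ and $W_2$ are small for $|\cdot|_{2,\tau}$,
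\begin{equation}\label{Qest}
|\mathcal Q(W_1)-\mathcal Q(W_2)|_{2,\tau}\leq C\sum_{j=1,2}\Big(|W_j|_{2,\tau}|W_1-W_2|_{3,\tau}+|W_j|_{3,\tau}|W_1-W_2|_{2,\tau}\Big).
\end{equation}

\emph{Step 4: the singular solution.} Choose a real function $W_*=\Pi_+W_*$ which is small in $H^{5/2}$ and does not belong to $H^3$. Consider the equation
\[W(t)=e^{(t-T)\Lambda}W_*+\int_0^te^{(t-t')\Lambda}\Pi_-\mathcal Q(W(t'))\,dt'-\int_t^Te^{(t-t')\Lambda}\Pi_+\mathcal Q(W(t'))\,dt'\]
for $W\in C([0,T];H^{5/2})$, with the norm
\[\|W\|_*=\sup_t|W(t)|_{5/2,\gamma(T-t)}+\Big(\int_0^T|W(t)|^2_{3,\gamma(T-t)}\,dt\Big)^{1/2}.\]
After conjugation by the weight $e^{\gamma(T-t)|k|}$, \eqref{dicho} bounds all the kernels by $Ce^{-c|k||t-t'|}$. We apply the inequalities of Young and Cauchy--Schwarz to each mode. The norm of the right-hand side is then at most
\[C\|W_*\|_{H^{5/2}}+C\Big(\int_0^T|\mathcal Q(W)|^2_{2,\gamma(T-t)}\,dt\Big)^{1/2}\leq C\|W_*\|_{H^{5/2}}+C\|W\|_*^2 .\]
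By \eqref{Qest} the right-hand side is a contraction on a small ball. Its fixed point is a real solution of \eqref{zak} with $\|W\|_*\leq C\|W_*\|_{H^{5/2}}$.

Applying Step 1 to complex translates of $W(t)$ gives the second property. At $t=0$ it shows that $(\theta_0,\nabla\theta_0,u_0-u_0^N)$ extends holomorphically to $|\operatorname{Im}x|<\gamma T$, where it is bounded by $C\|W_*\|_{H^{5/2}}$. Since $\gamma T>\lambda/N$, Cauchy's estimates give the first property when $W_*$ is small enough.

Finally $\Pi_+W(T)=W_*\notin H^3$, and $\Pi_+$ is bounded on $H^3$. Hence $W(T)\notin H^3$. As $\partial_x\psi_i=\llbracket\rho\,(\mathbf u\cdot(1,\partial_x\eta_i)-U)\rrbracket_i$, where $U$ stands for the constant $U_j$ in the $j$-th layer, the third property follows.
\end{proof}

\end{document}
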